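\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\def\m{\mathfrak m}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fn{\mathfrak n}
\def\cO{\mathcal O}

\begin{document}

\title{Multi-symbolic Rees algebras and toric singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X,\Delta)$ be a log canonical singularity of dimension $n$ whose boundary
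components span a subgroup of rank $r$ in the local class group. V.~V.~Shokurov
conjectured that the sum of the coefficients of $\Delta$ is at most $n+r$, with
equality only for toric singularities. We use multi-symbolic Rees algebras to
prove this in every characteristic, for singularities and for projective
contractions, and show that the toric conclusion holds as soon as the sum exceeds
$n+r-1$. In positive characteristic the proof needs neither resolution of
singularities nor the minimal model program.
\end{abstract}

\section{Introduction}

In \cite{Sh} V.~V.~Shokurov proposed a numerical characterization of toric
morphisms, and in particular of toric singularities, in terms of log canonical
pairs. In characteristic zero, Brown, McKernan, Svaldi and Zong \cite{BMSZ}
proved it when the base is a point, and Moraga and Svaldi \cite{MS} proved it
over an arbitrary base. Both proofs depend on the minimal model program. In this
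paper we approach the conjecture through multi-symbolic Rees algebras. Writing
$|\Delta|$ for the sum of the coefficients of a divisor $\Delta$, the local case
of our main result, Theorem \ref{main}, is the following.

\begin{theorem}\label{intro}
Let $X$ be a normal variety of dimension $n$ over an algebraically closed field
of any characteristic, and let $(X,\Delta)$ be log canonical at a closed point
$x$ which lies on every component of $\Delta$. Let $r$ be the rank of the
subgroup of $\Cl(\cO_{X,x})$ generated by these components. Then
$|\Delta|\le n+r$. If $|\Delta|>n+r-1$, then $X$ is formally isomorphic at $x$ to
a toric singularity, in such a way that $\lfloor\Delta\rfloor$ is torus
invariant.
\end{theorem}

Theorem \ref{main} gives the same conclusion for a projective contraction
$X\to Z$ on which $-(K_X+\Delta)$ is nef. As far as we know, neither statement
was available in positive characteristic. In characteristic zero, \cite{MS}
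obtains the toric conclusion in the case of equality; the threshold $n+r-1$ is
that of \cite{BMSZ}, where the base is a point, and it is sharp by Example
\ref{quadric}. It should be noted that we compute ranks in the divisor class
group, whereas \cite{Sh} and \cite{BMSZ} work modulo algebraic equivalence. The
two agree when algebraically trivial classes are torsion, and we do not treat the
finer count otherwise. Nor do we consider mixed characteristic.

Our starting point is an idea of Singh \cite{Si}. To study the symbolic Rees
algebra of a divisorial ideal, he adjoins a further ideal so that the resulting
multi-symbolic Rees algebra has trivial canonical module, and then reads off its
properties from a single Frobenius action. We adjoin the canonical class and an
ample class to the components of $\Delta$. This gives an algebra $S$ with a single
Frobenius trace, and we show that $S$ is finitely generated and regular at its
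vertex when $|\Delta|$ is large.

That such a ring should be regular goes back to the local argument of
\cite[18.22]{Ko}, to unpublished work of Cheltsov, and to \cite{BMSZ}. Takagi and
Watanabe \cite{TW} detect regularity by the F-pure threshold of the maximal
ideal, using the Brian\c con--Skoda argument of \cite{LT}, and Pearson \cite{Pe}
applies this to Cox rings of complex varieties of Fano type. These arguments
require a Noetherian ring, and those using the Frobenius also require a
splitting. We have neither at the outset: a log canonical pair need not be
F-pure, see Example \ref{lines}. Instead we show that if $S$ has too many
generators, then the trace raises orders of vanishing. This produces a real
valuation of negative log discrepancy. Theorem \ref{approx} then replaces it by a
divisorial valuation, contradicting log canonicity.

\section{Preliminaries}

Throughout, $k$ is an algebraically closed field. When its characteristic is
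$p>0$, we write $q=p^e$, and $I^{[q]}$ denotes the ideal generated by the $q$th
powers of elements of $I$.

We fix a projective morphism of normal varieties $X\to Z$ under which $\cO_X$
pushes forward to $\cO_Z$, and a closed point $o\in Z$. Set
$(R,\m_R)=\cO_{Z,o}$ and $n=\dim X\ge1$. From now on we replace $X$ by
$X\times_Z\Spec R$, so that every prime divisor meets the closed fibre. Let $F$
be the function field of $X$, let $\Omega$ be a nonzero rational $n$-form, and set
$K=\dv\Omega$. We regard $H^0(D)=H^0(X,\cO_X(D))$ as a submodule of $F$.

Valuations are real valued and trivial on $k$, and carry the topology of
pointwise convergence. A valuation $v$ of $F$ \emph{lies over $o$} if it is
nonnegative on $R$ and positive on $\m_R$. This is an open condition, since it
can be tested on finitely many affine coordinates vanishing at $o$. Such a $v$
has a centre on $X$. For a Cartier divisor $D$, let $v\langle D\rangle$ be the
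value of a local equation of $D$ at the centre, and extend this linearly to
$\mathbb R$-Cartier divisors. If $f_1,\dots,f_l$ generate $\cO_X(D)$, then
\begin{equation}\label{local}
v\langle D\rangle=-\min_j v(f_j).
\end{equation}
Consequently $v\langle D\rangle$ is continuous in $v$ for every
$\mathbb R$-Cartier $D$.

A valuation is \emph{divisorial} if it has the form $w=\kappa\ord_E$, where
$\kappa>0$ and $E$ is a prime divisor on a normal model. In that case we set
$a(w,\Omega)=\kappa(1+\ord_E\Omega)$.

\begin{definition}
Let $\Delta$ be an effective $\mathbb R$-divisor with $K+\Delta$
$\mathbb R$-Cartier. The pair $(X,\Delta)$ is \emph{log canonical} if
$a(w,\Omega)\ge w\langle K+\Delta\rangle$ for all divisorial valuations $w$ with a
centre on $X$.

The morphism $X\to Z$ is \emph{formally toric} at $o$ if there is a projective
toric morphism $X'\to Z'$, and a torus fixed point $o'\in Z'$, such that the two
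morphisms become isomorphic after base change to the complete local rings at $o$
and $o'$.
\end{definition}

We use the following form of Izumi's theorem, which combines Rees's degree
formula \cite{Re1} with \cite{Re2}. If $(Q,\fn)$ is an excellent normal local
domain, there is a constant $C$ such that
\begin{equation}\label{izumi}
\ord_\fn(g)\le e(Q/gQ)\le C\ord_\fn(g)\qquad\text{for } 0\ne g\in\fn .
\end{equation}
Here $e(-)$ is the multiplicity; the first inequality is elementary.

\section{Multi-symbolic Rees algebras}

Let $\Delta=\sum a_iD_i$, where the $D_i$ are distinct prime divisors and
$a_i>0$. Fix a divisor $H$ which is very ample over $R$. Let $\Gamma$ be the
group of Weil divisors generated by $K$, $H$ and the $D_i$, and let $\Lambda$ be
its image in $\Cl(X)$. We set
$$
r=\operatorname{rank}\Lambda,\qquad N=n+r .
$$
Consider the multi-symbolic Rees algebra
$\bigoplus_{D\in\Gamma}H^0(D)U^D\subseteq F[\Gamma]$. The principal divisors in
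$\Gamma$ form a free group, so we may choose a homomorphism $\chi$ from this group
to $F^*$ with $\dv\chi(E)=E$. Dividing by the relations $\chi(E)U^{-E}=1$, as in
the construction of Cox rings \cite[\S1.4]{ADHL}, we obtain a ring
$$
S=\bigoplus_{L\in\Lambda}S_L,\qquad S_{[D]}\cong H^0(D),\qquad S_0=R .
$$
We continue to write homogeneous elements as $fU^D$. A nonzero such element has
the effective divisor $\dv f+D$, and it is a unit precisely when this divisor is
zero. Hence
$$
\m=\m_R\oplus\bigoplus_{L\ne0}S_L
$$
is a maximal ideal which contains every proper homogeneous ideal. It contains the
elements $x_i=U^{D_i}$. We do not assume that $S$ is Noetherian.

For homogeneous $u$, set
$$
\nu(u)=\lim_{m\to\infty}\tfrac1m\sup\{j: u^m\in\m^j\}.
$$

\begin{lemma}\label{krull}
If $u$ is nonzero and homogeneous, then $\nu(u)<\infty$. For each $L\in\Lambda$,
the submodules $\m^j\cap S_L$ define the $\m_R$-adic topology on $S_L$.
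\end{lemma}

\begin{proof}
Let $Q=\bigoplus_{d\ge0}H^0(dH)$, a normal domain with homogeneous maximal ideal
$\fn$. Choose a nonzero homogeneous $h\in S$ of degree $[dH]-L$ with $d\ge1$, and
identify $S_{[dH]}$ with $Q_d$. The module $\m^j\cap S_L$ is spanned by products
$u'$ of $j$ homogeneous elements of $\m$. The divisor of $hu'$ has at least $j$
components counted with multiplicity, so $e(Q_\fn/hu'Q_\fn)\ge j$. By
\eqref{izumi},
$$
h(\m^j\cap S_L)\subseteq\fn^{\lceil j/C\rceil}\cap Q_d\subseteq
\m_R^{\lceil j/C\rceil-d}Q_d
$$
for large $j$. The second assertion follows from the Artin--Rees lemma. If
$u\in S_L$ and $u^m\in\m^j$, the same argument with $h^m$ gives
$j/C\le\ord_\fn((hu)^m)\le m\,e(Q_\fn/huQ_\fn)$, which proves the first.
\end{proof}

By an \emph{approximation} $(B,\fb)$ we mean a subalgebra
$B=R[z_1,\dots,z_s]$ with its maximal ideal $\fb=(z_1,\dots,z_s)$, where the $z_i$
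are homogeneous elements of $\m$ that include generators of $\m_R$. The Veronese
subring of $S$ for a free subgroup of finite index in $\Lambda$ is a domain of
transcendence degree $N$ over $k$, and every homogeneous element of $S$ has a
power in it. It follows that $\dim B_\fb\le N$, and that $\dim S_\m=N$ if $S$ is
finitely generated over $R$.

\begin{lemma}\label{reduction}
Let $(B,\fb)$ be an approximation. There are $y_1,\dots,y_N\in\fb$ which generate
a reduction of $\fb B_\fb$. If $k$ has characteristic $p$ and
$\fc=(y_1,\dots,y_N)+\fb^2$, there is an integer $j_0$, independent of $q$, such
that
$$
\fb^{j+q}\subseteq\fc^{[q]}\fb^j\qquad\text{whenever } j\ge(N-1)q+j_0 .
$$
\end{lemma}

\begin{proof}
The reduction exists since $k$ is infinite and $\dim B_\fb\le N$. If $j_0$ is its
reduction number, then $\fb^{j+q}=(y)^{j+q-j_0}\fb^{j_0}$ in $B_\fb$. A monomial
of degree at least $Nq$ in the $y_i$ is divisible by some $y_i^q$, so the
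inclusion holds in $B_\fb$. Its right hand side is $\fb$-primary, so it holds in
$B$.
\end{proof}

\begin{proposition}\label{regular}
If $\dim_k\m/\m^2\le N$, then $S$ is finitely generated over $R$, the ring $S_\m$
is regular, and $X\to Z$ is formally toric at $o$. Given any homogeneous regular
system of parameters $y_1,\dots,y_N$, the toric structure may be chosen so that
the divisors of the $y_j$ are invariant.
\end{proposition}

\begin{proof}
Choose homogeneous elements $y_j$ giving a basis of $\m/\m^2$. Then
$S=k[y]+\m^j$ for all $j$. By Lemma \ref{krull} we have
$S_L=R[y]_L+\m_RS_L$, so $S=R[y]$ by Nakayama's lemma. Since $\dim S_\m=N$, the
ring $S_\m$ is regular, and $V=k[y_1,\dots,y_N]$ is a $\Lambda$-graded polynomial
ring with $V/(y)^j\cong S/\m^j$ for all $j$.

By Lemma \ref{krull} again, the completion of $V_L$ at the monomial maximal ideal
of $V_0$ is the $\m_R$-adic completion of $S_L$, compatibly with products. As
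$X=\Proj\bigoplus_{d\ge0}S_{[dH]}$, the required toric morphism is
$\Proj\bigoplus_{d\ge0}V_{[dH]}\to\Spec V_0$. The divisor of $y_j$ is defined by
the ideal $\bigoplus_d(y_jS)_{[dH]}$, which corresponds to the monomial ideal
$\bigoplus_d(y_jV)_{[dH]}$.
\end{proof}

We next record how valuations of $S$ see the boundary. Let $v$ be a real valued
function on the nonzero homogeneous elements of $S$ which satisfies the valuation
axioms. It induces a valuation $v$ of $F$ and a homomorphism
$\xi:\Gamma\to\mathbb R$ with $v(fU^D)=v(f)+\xi(D)$. Assume that $v$ lies over
$o$. For $\mathbb R$-Cartier $D\in\Gamma\otimes\mathbb R$, set
$$
\lambda_v(D)=\xi(D)-v\langle D\rangle .
$$
If $D\in\Gamma$ is Cartier and globally generated, \eqref{local} shows that
$\lambda_v(D)$ is the least value of $v$ on $S_{[D]}$, and that this value is
attained on any generating set. Thus $\lambda_v(D)\ge0$ for nef $D$ if $v\ge0$ on
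$S$, since $D+\varepsilon H$ is a positive combination of very ample divisors in
$\Gamma$. If $P=-(K+\Delta)$ is $\mathbb R$-Cartier, we have the identity
\begin{equation}\label{boundary}
v\langle K+\Delta\rangle-\xi(K)=\sum a_iv(x_i)+\lambda_v(P).
\end{equation}

For the rest of this section, assume that $k$ has characteristic $p$. Let
$\mathcal C$ be the Cartier operator on rational $n$-forms, and set
$\varphi^e(f)=\mathcal C^e(f\Omega)/\Omega$ for $f\in F$. For $M\in\Gamma$, this
maps $H^0(qM+(1-q)K)$ into $H^0(M)$. Since $K\in\Gamma$ and
$\varphi^e(g^qf)=g\varphi^e(f)$, we obtain well defined maps
$$
\varphi^e_M:S_{qM+(1-q)[K]}\longrightarrow S_M\qquad\text{for } M\in\Lambda .
$$
Extend each by zero in other degrees. Their sum is an additive map
$\varphi^e:S\to S$ with $\varphi^e(z^qu)=z\varphi^e(u)$ for all $z,u\in S$. If
$\Lambda$ has $p$-torsion, it may have several components on a given $S_L$. When
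$u$ is homogeneous, we shall write $\varphi^e_*(u)$ for any one of these
components.

\begin{lemma}\label{test}
There is a nonzero homogeneous element $c\in S$ with the following properties.
\begin{enumerate}
\item For every $e$, there is a homogeneous $h$ with $c=\varphi^e_*(ch)$.
\item For every nonzero homogeneous $u$, there are $e$, $i$, and a homogeneous $h$
with $c^i=\varphi^e_*(cuh)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a nonzero section $g$ of a multiple of $H$ whose nonvanishing locus is
regular. This locus is affine, hence strongly F-regular. So there is a
homogeneous $s\in S[1/g]$ with $\varphi^1_0(s)=1$. Take $c=g^m$ with $sg^m\in S$.
Then $c=\varphi^1_*(ch)$ for $h=sc^{p-1}$, and iterating gives (1). Strong
F-regularity also gives $e$ and a homogeneous $s'\in S[1/g]$ with
$\varphi^e_0(cus')=1$. Multiplying by $c^i$ for large $i$ gives (2).
\end{proof}

\section{Examples}

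\begin{example}
Let $X=Z$ be the cone $xy=zw$ at its vertex, and let $\Delta$ be the sum of the
four coordinate planes that it contains. Then $n=3$, $r=1$, and $|\Delta|=4$. The
ring $S$ is a localization of a polynomial ring in the four elements $x_i$, whose
degrees in $\Cl(X)=\mathbb Z$ are $1,1,-1,-1$.
\end{example}

\begin{example}\label{quadric}
Let $k$ have odd characteristic, let $X=Z$ be the hypersurface
$xy=z^2+w^2+u^2$ at the origin, and let $\Delta=\dv(zwu)$. The monomial
$(xyzwu)^{p-1}$ occurs in $((xy-z^2-w^2-u^2)zwu)^{p-1}$, so the pair is F-pure,
and hence log canonical by \cite{HW}. Here $n=4$, $r=0$, and $|\Delta|=n+r-1$.
The completion is an isolated hypersurface singularity of dimension four, so it
is factorial by Grothendieck's theorem. As it is not regular, it is not toric.
\end{example}

\begin{example}\label{lines}
Let $p$ be odd, $f=xy(x-y)(x-\theta y)$, and $\Delta=\frac12\dv f$ on the affine
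plane, where $\theta\ne0,1$. The pair is log canonical, with $|\Delta|=n+r=2$. If
$\theta$ is a supersingular Legendre parameter, then
$f^{(q-1)/2}\in(x^q,y^q)$ for all $q>1$. Thus even in the case of equality there
need be no Frobenius splitting along $\Delta$.
\end{example}

\section{Valuations in positive characteristic}

In this section $k$ has characteristic $p$. If $T$ is a nonzero linear functional
from a valued field $(F',v)$ to a subfield, set
$$
\delta_v(T)=\inf_{u\ne0}\,\bigl(v(Tu)-v(u)\bigr)\in[-\infty,\infty).
$$
For functionals $T':F''\to F'$ and $T$ in a tower, we have
\begin{equation}\label{tower}
\delta_v(TT')=\delta_v(T)+\delta_v(T').
\end{equation}
One inequality is clear. For the other, note that $T'$ sends $uu'/T'(u')$ to $u$
whenever $u\in F'$ and $T'(u')\ne0$.

\begin{definition}
Let $\Phi_\Omega:F\to F^p$ be the functional $f\mapsto\varphi^1(f)^p$. For a
valuation $v$ of $F$, set $A(v,\Omega)=-\delta_v(\Phi_\Omega)/(p-1)$.
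\end{definition}

This is the log discrepancy studied by Canton \cite{Ca}, following an observation
of Cascini, Musta\c t\u a and Schwede. We have
$A(v,g\Omega)=A(v,\Omega)+v(g)$ for $g\in F^*$, and \eqref{tower} gives
\begin{equation}\label{iterate}
\inf_{f\ne0}\,\bigl(q\,v(\varphi^ef)-v(f)\bigr)=-(q-1)A(v,\Omega).
\end{equation}
For a separating transcendence basis $t=(t_1,\dots,t_n)$, let $dt$ and $\dlog t$
be the corresponding $n$-forms. Since $\Phi_{\dlog t}(1)=1$, we have
$A(v,\dlog t)\ge0$. If $w=\kappa\ord_E$, we may choose $t$ so that $\dlog t$ has a
simple pole along $E$. Therefore
\begin{equation}\label{divisorial}
A(w,\Omega)\ge a(w,\Omega).
\end{equation}

Assuming the existence of log resolutions, Canton shows that $A$ agrees with the
usual extension of the log discrepancy from divisorial valuations. We need the
following statement without that assumption. The proof compares norms of traces
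in finite extensions, as in Temkin's work on K\"ahler seminorms \cite{Te}.

\begin{theorem}\label{approx}
Let $v$ be a valuation of $F$ with $A(v,\Omega)<\alpha<\infty$. Every
neighbourhood of $v$ contains a divisorial valuation $w$ with
$A(w,\Omega)<\alpha$.
\end{theorem}

\begin{lemma}\label{lift}
Let $t$ be a separating transcendence basis, $F_0=k(t)$, and let $\Omega$ be $dt$
or $\dlog t$. Let $\Phi_0:F_0\to F_0^p$ be the restriction of $\Phi_\Omega$, and
let $v_0$ be the restriction of a valuation $v$ with $A(v,\Omega)<\alpha<\infty$.
Suppose that valuations $v_1,v_2,\dots$ of $F_0$ converge to $v_0$, and that
$\delta_{v_i}(\Phi_0)\ge\delta_{v_0}(\Phi_0)$. Then every neighbourhood of $v$
contains an extension $w$ of some $v_i$, $i\ge1$, with $A(w,\Omega)<\alpha$.
\end{lemma}

\begin{proof}
Note that $\delta_{v_0}(\Phi_0)\ge\delta_v(\Phi_\Omega)>-\infty$. Let $w$ be an
extension of $v_i$, where $i\ge0$, and let $\Tr_w:\hat F\to\hat F_0$ be the trace
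between the completions at $w$. The number $s(w)=\delta_w(\Tr_w)$ is finite and
nonnegative. The bounded map $\Phi_0$ extends to $\hat F_0$. By separability
$\hat F=\hat F_0\otimes_{\hat F_0^p}\hat F^p$, and $\Phi_0\otimes1$ is the
continuous extension of $\Phi_\Omega$. The trace commutes with $p$th powers, so
$\Tr_w\Phi_\Omega=\Phi_0\Tr_w$, and $\delta_w(\Tr_w|_{\hat F^p})=ps(w)$. By
\eqref{tower},
\begin{equation}\label{different}
A(w,\Omega)=-\frac{\delta_{v_i}(\Phi_0)}{p-1}+s(w).
\end{equation}

Fix $\varepsilon>0$. By the approximation theorem there is $u\in F$ such that
$v_0(\Tr_vu)<v(u)+s(v)+\varepsilon$, and $v'(u)>v_0(\Tr_vu)$ for every extension
$v'\ne v$ of $v_0$. The trace $\Tr$ of $F/F_0$ is the sum of the local traces, so
$v_0(\Tr u)=v_0(\Tr_vu)$. For the same reason each $v_i$ has an extension $w_i$
with
$$
w_i(u)+s(w_i)\le v_i(\Tr u).
$$
For $f\in F^*$ the sequence $w_i(f)$ is bounded, as we see from the minimal
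polynomials of $f$ and $f^{-1}$. Hence a subnet of the $w_i$ converges to an
extension of $v_0$. Its value on $u$ is at most $v_0(\Tr u)$, so it is $v$. Along
this subnet $s(w_i)<s(v)+\varepsilon$ eventually, and \eqref{different} gives
$A(w_i,\Omega)<A(v,\Omega)+\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Since $w(g)$ is continuous in $w$, we are free to change $\Omega$. Call
$t_1,\dots,t_l\in F^*$ \emph{independent} for $v$ if
$v(\sum b_\beta t^\beta)=\min\{v(t^\beta):b_\beta\ne0\}$ for all polynomials over
$k$. Let $l\le n$ be the largest size of an independent set. We use descending
induction on $l$.

We may assume that such a set is part of a separating transcendence basis
$t_1,\dots,t_n$. This is clear if $v$ is trivial. Otherwise, replace $t_j$ by
$t_j+h^{pm}g_j$, where $v(h)>0$ and $m$ is large. This preserves independence,
and suitable $g_j$ make the $dt_j$ linearly independent.

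If $l=n$, then $v_0$ is a monomial valuation of $k(t)$. Approximate it by monomial
valuations $v_i$ with nonzero rational weights. For $\Omega=\dlog t$, the map
$\Phi_0$ retains the monomials which are $p$th powers and kills the others, so
$\delta(\Phi_0)=0$ for all these valuations. Extensions of the $v_i$ are
divisorial, and Lemma \ref{lift} applies.

If $l<n$, set $F_1=k(t_1,\dots,t_{n-1})$, $y=t_n$, and $\Omega=dt$. For
$g\in F_1[y]$ write $g(y+T)=\sum_j\partial^{[j]}(g)T^j$, and for $s\in\mathbb R$
set
$$
v^s(g)=\min_j\,\bigl(v(\partial^{[j]}g)+js\bigr).
$$
This is the restriction of a Gauss valuation of $F_0[T]$, so it defines a
valuation of $F_0$. Let $s_0\in(-\infty,\infty]$ be the supremum of
$(v(g)-v(\partial^{[j]}g))/j$ over all $g\ne0$ and $j\ge1$. Then $v^s$ converges
to $v_0$ as $s$ increases to $s_0$. For $s<s_0$ there is $g$ with $v^s(g)<v(g)$.
The initial form of $g(y+T)$ then involves $T$, so $t_1,\dots,t_l,g$ are
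independent for $v^s$.

The map $\Phi_0$ is the Hasse derivative of order $(p-1,\dots,p-1)$ in $t$. It
preserves $F_1[y]$ and commutes with each $\partial^{[j]}$. Hence
$v^s(\Phi_0g)\ge v^s(g)+\delta_{v_0}(\Phi_0)$ on $F_1[y]$, and the same follows
on $F_0$ by clearing denominators with $p$th powers. Lemma \ref{lift} now gives
$w$ arbitrarily close to $v$, with $A(w,\Omega)<\alpha$ and with $l+1$
independent elements. The inductive hypothesis applies to $w$.
\end{proof}

\section{An application to toric geometry}

We retain the notation of Section 3. Note that $r$ is at most the rank of
$\Cl(X)$. Our main theorem is:

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of any characteristic. Assume that
$(X,\Delta)$ is log canonical, and that $-(K+\Delta)$ is nef on the fibre over
$o$. Then $|\Delta|\le n+r$.

If $|\Delta|>n+r-1$, then $S$ is finitely generated over $R$, the ring $S_\m$ is
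regular, and $X\to Z$ is formally toric at $o$ with $\lfloor\Delta\rfloor$ torus
invariant.
\end{theorem}

We deduce it from the following two estimates.

\begin{proposition}\label{key}
Assume the hypotheses of Theorem \ref{main}.
\begin{enumerate}
\item If $\dim_k\m/\m^2>N$, then $|\Delta|\le N-1$.
\item Suppose that $S$ is finitely generated over $R$, and that $S_\m$ is regular
with homogeneous regular parameters $y_1,\dots,y_N$. If $w$ is the monomial
valuation giving $y_j$ the positive integer weight $\omega_j$, then
$\sum a_iw(x_i)\le\sum\omega_j$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $|\Delta|>N-1$. By (1) and Proposition \ref{regular}, the ring
$S$ is finitely generated and $S_\m$ is regular. Taking all weights to be $1$ in
(2) gives $|\Delta|\le N$.

Let $I=\{i:a_i=1\}$, and let $l$ be the dimension of the span of
$\{x_i:i\in I\}$ in $\m/\m^2$. Choose homogeneous regular parameters of which the
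first $l$ are among these $x_i$. Give them weight $2$, and give the remaining
parameters weight $1$. Then $w(x_i)\ge2$ for $i\in I$, so (2) yields
$|\Delta|+|I|\le N+l$. Hence $l>|I|-1$, and so the $x_i$ with $i\in I$ are all
among the parameters. Proposition \ref{regular} completes the proof.
\end{proof}

Theorem \ref{intro} is the case $X=Z$ and $H=0$. There the class of $K$ lies in
the rational span of the classes of the $D_i$, since $K+\Delta$ is
$\mathbb R$-Cartier, so the two definitions of $r$ agree.

For the remainder of this section $k$ has characteristic $p$, and $c$ is the
element of Lemma \ref{test}.

\begin{definition}
An \emph{order function} is a function $\mu$ from the homogeneous elements of $S$
to $[0,\infty]$, with $\mu(0)=\infty$ and $\mu(k^*)=0$, such that
$$
\mu(uu')\ge\mu(u)+\mu(u'),\qquad \mu(u^m)=m\mu(u),\qquad
\mu(u+u')\ge\min\{\mu(u),\mu(u')\},
$$
the last for elements of equal degree. It is \emph{$\tau$-bounded} if
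$\mu(\varphi^e_*(cu))\ge\mu(u)/q-\tau$ for all $e$ and all homogeneous $u$.
\end{definition}

\begin{proposition}\label{bounded}
Assume the hypotheses of Theorem \ref{main}. Let $\mu_0$ be a $\tau$-bounded order
function which is finite on $c$ and positive on $\m_R$. Then
$\sum a_i\mu_0(x_i)\le\tau$.
\end{proposition}

\begin{proof}
We first pass to a valuation, by Berkovich's argument for the nonemptiness of the
spectrum \cite[\S1.2]{Be}. If $\mu$ is a $\tau$-bounded order function and
$\mu(g)<\infty$, set
$$
\mu_g(u)=\lim_{m\to\infty}\bigl(\mu(ug^m)-m\mu(g)\bigr).
$$
The sequence is nondecreasing. Its limit is an order function with $\mu_g\ge\mu$
and $\mu_g(gu)=\mu(g)+\mu_g(u)$. It is $\tau$-bounded, because
$g^m\varphi^e_*(cu)=\varphi^e_*(cug^{mq})$.

Consider the $\tau$-bounded order functions $\mu\ge\mu_0$ which satisfy
$\mu(cu)=\mu_0(c)+\mu(u)$ for all $u$. This set contains $(\mu_0)_c$, and is
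closed under suprema of chains and under $\mu\mapsto\mu_g$. Let $v$ be a maximal
element. For $u\ne0$, Lemma \ref{test}(2) gives
$v(u)\le v(uh)\le q(i\mu_0(c)+\tau)<\infty$. By maximality $v_g=v$ for all
$g\ne0$, so $v$ is additive on products. It therefore induces a valuation $v$ of
$F$ lying over $o$, and a homomorphism $\xi$, as in Section 3.

Fix $e$ and $f\in F^*$. Multiplying $f$ by a $q$th power does not change
$q\,v(\varphi^ef)-v(f)$. After doing so, we may assume that
$fU^{qM+(1-q)K}=cu$ with $u\in S$, for some multiple $M$ of $H$. Since $v$ is
$\tau$-bounded,
$$
q\bigl(v(\varphi^ef)+\xi(M)\bigr)\ge v(f)+q\xi(M)+(1-q)\xi(K)-v(c)-q\tau .
$$
Using \eqref{iterate} and letting $e\to\infty$, we obtain
$A(v,\Omega)\le\xi(K)+\tau$.

By Theorem \ref{approx}, for any $\alpha>A(v,\Omega)$ there are divisorial
valuations $w$ arbitrarily close to $v$ with $A(w,\Omega)<\alpha$. We may assume
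that they lie over $o$. Log canonicity and \eqref{divisorial} give
$w\langle K+\Delta\rangle<\alpha$, so
$v\langle K+\Delta\rangle\le A(v,\Omega)$ by continuity. As $v\ge0$ on $S$ and $P$
is nef, \eqref{boundary} shows that
$$
\sum a_i\mu_0(x_i)\le\sum a_iv(x_i)\le v\langle K+\Delta\rangle-\xi(K)\le\tau .
\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} in characteristic $p$]
(1) We first claim that
\begin{equation}\label{nosplit}
\varphi^e_*(u)\in\m\quad\text{for homogeneous } u\in\m^j
\text{ with } j>(N-1)(q-1).
\end{equation}
If not, we may scale $u$ so that $\varphi^e_0(u)=1$. Choose an approximation
$(B,\fb)$ such that $u\in\fb^jS$, and such that $\fb$ contains $N+1$ elements
which are linearly independent modulo $\m^2$. Set $q'=q^i$ and
$u'=u^{1+q+\dots+q^{i-1}}$, so that $\varphi^{ie}(u')\in1+\m$. For large $i$ we
have $j(q'-1)/(q-1)\ge(N-1)q'+j_0$. Hence for every $z\in\fb$, Lemma
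\ref{reduction} gives $z^{q'}u'\in\fc^{[q']}S$, and so
$z\varphi^{ie}(u')\in\fc S$. Therefore
$\fb\subseteq(y_1,\dots,y_N)S+\m^2$, a contradiction.

We now show that the order function $\nu$ of Section 3 is $(N-1)$-bounded. Let
$u$ be homogeneous, and let $t$ be a real number with $N-1\le t<\nu(u)/q$. Set
$l=\lfloor t\rfloor-N+1$. There is an approximation $(B,\fb)$ with
$u^m\in\fb^sS$ for some $s/m>tq$. For large $q'=p^{e'}$, it follows that
$u^{q'}\in\fb^jS$, where $j=(l+N-1)qq'+j_0$. Applying Lemma \ref{reduction} $l$
times,
$$
u^{q'}\in(\fb^l)^{[qq']}\,\fb^{(N-1)qq'+j_0}S ,
$$
where we have enlarged $j_0$, if necessary, to be positive. By Lemma
\ref{test}(1), there is a homogeneous $h$ with
$\varphi^e_*(cu)=\varphi^{e+e'}_*(chu^{q'})$. By \eqref{nosplit}, this element
lies in $\fb^l\m\subseteq\m^{l+1}$. Since $l+1>t-(N-1)$, the function $\nu$ is
$(N-1)$-bounded. It is finite on $c$ by Lemma \ref{krull}, and is at least $1$ on
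homogeneous elements of $\m$. Proposition \ref{bounded} gives $|\Delta|\le N-1$.

(2) The homogeneous ideals $\m$ and $(y_1,\dots,y_N)$ agree, since they do so
after localizing at $\m$. Thus an element $u$ is an $S$-linear combination of
monomials $y^\beta$ of weight at least $w(u)$. Writing $\beta=q\beta'+\gamma$ with
$0\le\gamma_j<q$, we have $\varphi^e(y^\beta S)\subseteq y^{\beta'}S$, and
$y^{\beta'}$ has weight at least $w(u)/q-\sum\omega_j$. Hence $w$ is
$(\sum\omega_j)$-bounded, and Proposition \ref{bounded} applies.
\end{proof}

\section{Characteristic zero}

It remains to prove Proposition \ref{key} when $k$ has characteristic zero. Here
the generator of the canonical module of $S$ takes the place of the Frobenius
trace, and Skoda's theorem takes the place of Lemma \ref{reduction}.

For each prime $\ell$, the $\ell$-torsion of $\Lambda$ embeds in
$F^*/F^{*\ell}$, so $S$ is a domain by Kummer theory. It is the ring of functions
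on a torsor $\hat X$ under $\Hom(\Lambda,k^*)$ over the smooth locus of $X$.
Choose $L_1,\dots,L_r\in\Gamma$ which give a basis of $\Lambda$ modulo torsion,
and set
$$
\Theta=U^{-K}\,\Omega\wedge\dlog U^{L_1}\wedge\dots\wedge\dlog U^{L_r}.
$$
Trivializing the divisors locally shows that $\Theta$ is a nowhere vanishing
$N$-form on $\hat X$. Consequently every regular $N$-form on $\hat X$ lies in
$S\Theta$.

Let $w$ be a divisorial valuation of the fraction field of $S$ whose restriction
to $F$ lies over $o$. The restriction is divisorial or trivial. In the first case
choose $t$ with $a(w|_F,\dlog t)=0$, and in the second choose any $t$. A wedge of
logarithmic differentials has at most a simple pole along $w$, so log canonicity
gives $a(w,U^K\Theta)\ge w(\Omega/\dlog t)\ge w\langle K+\Delta\rangle$. By
\eqref{boundary},
\begin{equation}\label{zero}
a(w,\Theta)\ge\sum a_iw(x_i)+\lambda_w(P).
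\end{equation}

\begin{proof}[Proof of Proposition \ref{key} in characteristic zero]
(2) Since $w\ge0$ on $S$, we have $\lambda_w(P)\ge0$. Since $dy\in S\Theta$, we
have $a(w,\Theta)\le a(w,dy)=\sum\omega_j$. Now apply \eqref{zero}.

(1) Let $(B,\fb)$ be an approximation with the same fraction field as $S$, and
assume that $\fb$ contains $N+1$ elements which are linearly independent modulo
$\m^2$. For $t\ge0$, let $J_t$ be the set of rational functions $g$ such that
$$
a(w,g\Theta)>t\,w(\fb)\qquad\text{for all divisorial $w$ with $w\ge0$ on $B$}.
$$
If $W\to\Spec B$ is a log resolution with $\fb\cO_W=\cO_W(-G)$, then
$J_t\Theta=H^0(W,\omega_W(-\lfloor tG\rfloor))$. The module $J_0$ is nonzero and
graded, and it grows when $B$ is enlarged. It is contained in $S$, since the
valuations along prime divisors of $\hat X$ are nonnegative on $B$.

Let $y_1,\dots,y_N$ be as in Lemma \ref{reduction}. Skoda's theorem states that
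$$
J_tB_\fb=(y_1,\dots,y_N)J_{t-1}B_\fb\qquad\text{for } t\ge N .
$$
Its proof in \cite[\S9.6]{La}, by the Koszul complex of the $y_i$ and local
vanishing on $W$, does not require $B$ to be smooth. If some $g\in J_{N-1}$ were
not in $\m$, then $g\fb\subseteq J_N$ would give
$\fb\subseteq(y_1,\dots,y_N)S_\m$, contrary to the choice of $\fb$. Hence
$J_{N-1}\subseteq\m$, and Skoda's theorem yields
\begin{equation}\label{skoda}
J_t\subseteq\m^{\lfloor t\rfloor-N+2}\qquad\text{for } t\ge N-1 .
\end{equation}

After enlarging $B$, we may fix a nonzero element $c\in J_0\cap B$ of degree
$[dH]$ with $d\ge1$. Given $0<\varepsilon<1$, write $P+\varepsilon H$ as a
positive combination of very ample divisors in $\Gamma$. Enlarge $B$ further so
that it contains generating sections of these divisors, so that $x_i\in\fb$ for
all $i$, and so that $c^m\in\fb^s$ for some $s/m>\nu(c)-\varepsilon$.

Let $w$ be divisorial and nonnegative on $B$. If $w(\fb)=0$, then
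$a(w,c\Theta)>0$ because $c\in J_0$. If $w(\fb)>0$, then $w$ lies over $o$, and
$\lambda_w(P)\ge-\varepsilon\lambda_w(H)\ge-\varepsilon w(c)$. In this case
\eqref{zero} gives
$$
a(w,c\Theta)\ge\bigl((1-\varepsilon)(\nu(c)-\varepsilon)+|\Delta|\bigr)\,w(\fb).
$$
Recall that $\nu(c)$ is finite by Lemma \ref{krull}. If $|\Delta|>N-1$ and
$\varepsilon$ is small, it follows that $c\in J_t$ for some $t>\nu(c)+N-1$. By
\eqref{skoda}, we then have $\nu(c)\ge\lfloor t\rfloor-N+2>\nu(c)$, which is
impossible.
\end{proof}

\end{document}
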